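\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}

\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\CC{{\mathcal C}}
\def\KK{{\mathcal K}}
\def\VV{{\mathcal V}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\title[Isoperimetry in hyperbolic space]
{Potentials, reflections and the isoperimetric inequality for submanifolds of hyperbolic space.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that submanifolds of hyperbolic space, of any dimension and codimension, satisfy the isoperimetric and Michael--Simon inequalities with the sharp Euclidean constant. This was known in codimension at most four. Our isoperimetric inequality holds also for varifolds, and has an additional term coming from the curvature, which makes it exact for geodesic discs in dimension two. The proof starts from the Newton potential of the submanifold and uses reflections in spheres to turn it into an $m$-subharmonic function with small gradient.
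\end{abstract}

\maketitle

\section{Introduction}

A smooth function on a Riemannian manifold is {\it $m$-subharmonic} if its Hessian has nonnegative trace on every tangent $m$-plane. These functions are to minimal submanifolds what plurisubharmonic functions are to complex ones. Berndtsson, \cite{Berndtsson}, develops this analogy, and uses the $m$-subharmonicity of the Riesz kernel to estimate the volume of a minimal manifold through a given point, extending a theorem of Brendle and Hung, \cite{Brendle-Hung}.

Here we apply potentials of such kernels to the isoperimetric problem. Let $M$ be a compact submanifold of dimension $m\geq 2$ in the hyperbolic space $\HH^n$ of curvature $-1$. Let $V$ be its volume, $H$ its mean curvature vector, and $L=|\partial M|+\int_M|H|$. Our main result is that
\be\label{main}
L^m\geq m^m\omega_m V^{m-1}+\frac{m^2}{4}V^2L^{m-2},
\ee
where $\omega_m$ is the volume of the Euclidean unit $m$-ball (Theorem \ref{isothm}). There is no restriction on the codimension or the topology, and $M$ may be a varifold. The constant $m^m\omega_m$ is best possible. For $m=2$ the inequality reads $L^2\geq 4\pi V+V^2$, with equality for all totally geodesic round discs. As a consequence, the Michael--Simon inequality holds in $\HH^n$ with the sharp Euclidean constant (Corollary \ref{sobolev}). Letting the curvature tend to zero we also get the sharp inequality in $\R^n$ (Corollary \ref{euclid}).

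With nonsharp constants, inequalities of this kind are due to Allard, \cite{Allard}, Michael and Simon, \cite{Michael-Simon}, and Hoffman and Spruck, \cite{Hoffman-Spruck}. For area minimizers the sharp constant was found by Almgren, \cite{Almgren}; see \cite{OpenAI} for nonpositive curvature. For general submanifolds of $\R^n$ it was obtained by Brendle, \cite{Brendle}, in codimension at most two (see \cite{Santilli}, \cite{Tsiamis} for varifolds), by Han and Xu, \cite{Han-Xu}, in codimension three and four, and in \cite{Surfaces} for two-dimensional minimal surfaces. In $\HH^n$, Choe and Gulliver, \cite{Choe-Gulliver}, proved \eqref{main} for minimal surfaces with radially connected boundary. The closest earlier result is that of Impera, Rimoldi and Veronelli, \cite{IRV}, who get the Euclidean constant in $\HH^n$ in codimension at most four. The limits on the codimension in \cite{Brendle}, \cite{Han-Xu} and \cite{IRV} come from an integration over the normal bundle. (Sharp $L^p$-Sobolev inequalities in arbitrary codimension are known for $p\geq 2$, \cite{Case-Mengesha}, \cite{Xu-Zhu}, but do not give the isoperimetric inequality.)

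We make no use of the normal bundle. Instead we construct an $m$-subharmonic function on all of $\HH^n$ whose Hessian has large trace along $M$, and whose gradient is bounded in terms of $V$ alone (Theorem \ref{potthm}). The Newton potential of $M$ (section 3) has the first of these properties but not the second. In section 4 we flatten it by Kelvin reflections, and in section 5 we show that a suitable average of the flattened potentials has both properties.

Several classical ideas lie behind this. The flattening imitates partial balayage, \cite{Gustafsson-Sakai}, and comparison with Kelvin transforms is familiar from the method of moving spheres, \cite{Li-Zhu}. For $m=2$ the gradient bound is modelled on the Ahlfors--Beurling estimate for the Cauchy transform, \cite{Ahlfors-Beurling}. The average plays the same role as the line of image charges in the vector field of \cite{2Brendle}.

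For $m\geq3$, \eqref{main} is not an equality for geodesic balls, and we do not obtain the exact comparison with balls in $\HH^m$. We return to this at the end of the paper.

\section{Preliminaries.}

Throughout, $2\leq m\leq n$ and
$$
k=m/2-1.
$$
If $P$ is a tangent $m$-plane, we write $\Delta_Pu$ for the trace over $P$ of the Hessian of $u$, and $\nabla^Pu$ for the projection of the gradient to $P$. Similarly $\dv_P$ is the trace over $P$ of the covariant derivative of a vector field.

An $m$-varifold $\VV$ is a positive Radon measure on the bundle of tangent $m$-planes, see \cite{Allard}. Our varifolds are nonzero and have compact support. We let $\mu$ be the projection of $\VV$ to $\HH^n$, and $V$ its total mass. The total first variation of $\VV$ is the smallest number $L$ such that
\be\label{variation}
\int \dv_P v\, d\VV\leq L\sup|v|
\ee
for all smooth vector fields $v$. A measure $\mu$ has {\it density at least one} if
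\be\label{density}
\liminf_{r\to0}\frac{\mu(B(x,r))}{\omega_mr^m}\geq1
\ee
for $\mu$-almost every $x$. A compact immersed submanifold $M$, with or without boundary, defines a varifold of density at least one. Its mass is $V=|M|$, and by the divergence theorem
\be\label{smoothL}
L\leq|\partial M|+\int_M|H|,
\ee
where $H$ is the trace of the second fundamental form.

We use the hyperboloid model
$$
\HH^n=\{x\in\R^{n+1};\ x\cdot x=1,\ x_0>0\},\qquad x\cdot z=x_0z_0-\sum_{j=1}^nx_jz_j,
$$
in which $x\cdot z=\cosh d(x,z)$. To make conformal maps linear we add one more variable. On $\R^{n+1}\times\R$ we put
$$
[(\xi,\eta),(\xi',\eta')]=\xi\cdot\xi'-\eta\eta'.
$$
This is again a Lorentz product. Let $\KK$ be the future cone of all $Y=(\xi,\eta)$ with $[Y,Y]\geq0$ and $\xi_0>0$, and let $\CC\subset\KK$ be the light cone, where $[Y,Y]=0$. The product of two vectors in $\KK$ is positive, unless they are proportional and lie in $\CC$, in which case it is zero. To a point $x$ of $\HH^n$ we always associate the vector
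$$
X=(x,1)\in\CC.
$$
If $[Q,Q]<0$, the {\it reflection}
\be\label{reflection}
\sigma Y=Y-2\frac{[Y,Q]}{[Q,Q]}Q
\ee
is an involution which preserves the Lorentz product and the cone $\KK$. For $Q=(c,\cosh r)$, with $c$ in $\HH^n$, it represents inversion in the sphere with center $c$ and radius $r$.

The only second derivatives we need to compute are those in the next lemma. It is a hyperbolic version of the $m$-subharmonicity of the regularized Riesz kernels in \cite{Berndtsson}, Lemma 6.1.

\begin{lma}\label{kernel}
Let $Z\in\KK$ and $u(x)=[X,Z]$. At points where $u>0$ we have, for every $m$-plane $P$,
$$
-\Delta_Pu^{-k}\geq\frac{km}{2}\left(u^{-k}+[Z,Z]u^{-k-2}\right)
$$
if $m\geq3$, and
$$
\Delta_P\log u\geq1+[Z,Z]u^{-2}
$$
if $m=2$.
\end{lma}
\begin{proof}
Write $Z=(z,\zeta)$, so that $u=x\cdot z-\zeta$. The Hessian of $u$ is $x\cdot z$ times the metric, and
$$
|\nabla u|^2=(x\cdot z)^2-z\cdot z=u^2+2\zeta u-[Z,Z].
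$$
Hence
$$
u\Delta_Pu-\frac m2|\nabla^Pu|^2\geq mu(u+\zeta)-\frac m2|\nabla u|^2=\frac m2\left(u^2+[Z,Z]\right).
$$
Since $k+1=m/2$, the left hand side equals $-k^{-1}u^{k+2}\Delta_Pu^{-k}$ when $m\geq3$. When $m=2$ it equals $u^2\Delta_P\log u$.
\end{proof}

\section{Newton potentials}

Let $\mu$ be a positive measure with compact support in $\HH^n$ and total mass $V>0$. Fix $0<\epsilon<1$, and put
$$
\zeta=\sqrt{1-\epsilon^2},\qquad Z_z=(z,\zeta)
$$
for $z$ in $\HH^n$. Then $Z_z\in\KK$ and $[Z_z,Z_z]=\epsilon^2$. We define the potential of $\mu$ on the whole light cone. If $m\geq3$ we let
$$
N(Y)=\int[Y,Z_z]^{-k}d\mu(z),\qquad U=N^{-1/k},
$$
and if $m=2$ we let
$$
\log U(Y)=\frac1V\int\log[Y,Z_z]\,d\mu(z).
$$
In both cases $U$ is a smooth positive function on $\CC$, homogeneous of degree one. We also introduce the smoothed density of $\mu$,
$$
D(x)=D_\epsilon(x)=\epsilon^2\int[X,Z_z]^{-k-2}d\mu(z).
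$$
Integrating Lemma \ref{kernel} we get, for $m\geq3$ and $m=2$ respectively,
\be\label{direct}
-\Delta_PN(X)\geq\frac{km}{2}\left(N(X)+D\right),\qquad \Delta_P\log U(X)\geq1+\frac DV .
\ee
If $\sigma$ is a reflection, then $[\sigma X,Z_z]=[X,\sigma Z_z]$ and $\sigma Z_z\in\KK$. The lemma therefore also gives
\be\label{reflected}
-\Delta_P\big(N(\sigma X)\big)\geq\frac{km}{2}N(\sigma X),\qquad \Delta_P\big(\log U(\sigma X)\big)\geq1 .
\ee

\begin{lma}\label{denslma}
If \eqref{density} holds at $x$, then
$$
\liminf_{\epsilon\to0}D_\epsilon(x)\geq\Lambda:=2^{k+2}\omega_m.
$$
\end{lma}
\begin{proof}
Let $h_\epsilon(r)=\left((\cosh\epsilon r-\zeta)/\epsilon^2\right)^{-k-2}$. This function decreases to zero as $r\to\infty$. When $\epsilon\to0$ it converges pointwise, together with its derivative, to $h(r)=\left((1+r^2)/2\right)^{-k-2}$. Since $2k+2=m$,
$$
D_\epsilon(x)=\int_0^\infty-h_\epsilon'(r)\,\epsilon^{-m}\mu(B(x,\epsilon r))\,dr.
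$$
By Fatou's lemma the lower limit is at least
$$
\int_0^\infty-h'(r)\,\omega_mr^m dr=2^{k+2}\omega_m\int_0^\infty\frac{mr^{m-1}dr}{(1+r^2)^{m/2+1}}=2^{k+2}\omega_m.
$$
\end{proof}

\section{Balayage by reflections}

The gradient of the potential may be very large where $\mu$ is concentrated. The idea is now to replace the potential inside a ball by its Kelvin transform plus a radial term, and to choose for each point the ball that gives the best result. It turns out to be simplest to use as parameter the reflected point rather than the ball, so the reflections will appear only in the proof of Proposition \ref{support}.

For $\lambda>0$ and $\tau>0$ we put
$$
F_\lambda(\tau)=-\frac1k\log(\tau^{-k}+\lambda)\quad(m\geq3),\qquad
F_\lambda(\tau)=\frac{V}{V+\lambda}\log\tau\quad(m=2).
$$
In both cases
$$
s:=\tau F_\lambda'(\tau)
$$
lies strictly between 0 and 1, and $F_\lambda(\tau)-\log\tau\to-\infty$ as $\tau\to\infty$.

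Let $x$ be a point in $\HH^n$. We say that a pair $(\tau,\rho)$ is {\it admissible} at $x$ if either $\rho=1$ and $\tau=U(X)$, or $0<\rho<1$ and
\be\label{tau}
\tau=\frac{2(1-\rho)U(Y)}{[Z,Y]},\qquad Z=(x,2\rho-1),
\ee
for some $Y$ in $\CC$. Notice that $[Z,Z]=4\rho(1-\rho)>0$, so the denominator is positive, and that $\tau$ does not change if we multiply $Y$ by a positive number. Admissibility does not depend on $\lambda$. We define
\be\label{phi}
\phi_\lambda(x)=\sup\left(F_\lambda(\tau)+\log\rho\right),
\ee
where the supremum is taken over all pairs that are admissible at $x$.

\begin{lma}\label{attained}
The supremum in \eqref{phi} is attained, and $\phi_\lambda$ is continuous.
\end{lma}
\begin{proof}
We may normalize $Y=(\xi,\eta)$ by $\xi_0=1$, so that it ranges over a compact set. We have $x\cdot\xi>0$ and $x\cdot\xi\geq|\eta|$, since $(x,0)$ and $(x,\pm1)$ lie in $\KK$. Hence $[Z,Y]\geq2\min(\rho,1-\rho)\,x\cdot\xi$, and
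\be\label{taubound}
\tau\leq\frac{U(Y)}{x\cdot\xi}\max\left(1,\frac{1-\rho}{\rho}\right).
\ee
Consider a sequence $(x_j,Y_j,\rho_j)$ with $0<\rho_j<1$ that converges to $(x,Y,\rho)$. If $\rho=0$, then $\tau_j\leq C/\rho_j$, so $F_\lambda(\tau_j)+\log\rho_j\to-\infty$. If $0<\rho<1$, the pairs $(\tau_j,\rho_j)$ converge to a pair which is admissible at $x$. If $\rho=1$, then $\limsup\tau_j\leq U(X)$. Indeed, this follows from \eqref{taubound} if $Y$ is proportional to $X$, and otherwise $[X,Y]>0$ and $\tau_j\to0$.

In each case the upper limit of $F_\lambda(\tau_j)+\log\rho_j$ is at most the value at some pair admissible at $x$. The same is clear for sequences with $\rho_j=1$. Hence the supremum is attained, and $\phi_\lambda$ is upper semicontinuous. As a supremum of continuous functions of $x$ it is also lower semicontinuous.
\end{proof}

We say that $\psi$ {\it supports} $\phi$ at $x$ if $\psi$ is smooth near $x$, $\psi\leq\phi$ near $x$, and $\psi(x)=\phi(x)$.

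\begin{prop}\label{support}
Let $(\tau,\rho)$ realize the supremum in \eqref{phi} at $x$, and let $s=\tau F_\lambda'(\tau)$. Then $\phi_\lambda$ is supported at $x$ by a function $\psi$ such that
\be\label{gradient}
1-|\nabla\psi(x)|^2\geq\frac{1-s}{\rho},
\ee
and $\Delta_P\psi\geq0$ for all $m$-planes $P$ at $x$. If $D(x)\geq\lambda$, then moreover $\Delta_P\psi\geq m/2$ for all these planes.
\end{prop}
\begin{proof}
When $m\geq3$ we will use that, if $f=e^{-k\psi}$,
\be\label{log}
\Delta_P\psi=-\frac{\Delta_Pf}{kf}+k|\nabla^P\psi|^2\geq-\frac{\Delta_Pf}{kf}.
\ee

Assume first that $\rho=1$. We then take $\psi=F_\lambda(U(X))$. If $m\geq3$ we have $f=N(X)+\lambda$, so \eqref{direct} and \eqref{log} give
$$
\Delta_P\psi\geq\frac m2\,\frac{N(X)+D}{N(X)+\lambda}.
$$
If $m=2$, \eqref{direct} gives $\Delta_P\psi\geq(V+D)/(V+\lambda)$. This proves the claims about $\Delta_P\psi$.

Let $v$ be the gradient of $\log U(X)$ at $x$. For small $t>0$ we compare with the admissible pair $(\tau_t,1-t)$ given by $Y=(\exp_x(2tv),1)$. Here
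$$
[Z,Y]=\cosh(2t|v|)-1+2t=2t\left(1+t|v|^2+O(t^2)\right),
$$
and $\log U(Y)=\log\tau+2t|v|^2+O(t^2)$. Thus $\log\tau_t=\log\tau+t|v|^2+O(t^2)$, and
$$
F_\lambda(\tau_t)+\log(1-t)=\phi_\lambda(x)+t\left(s|v|^2-1\right)+O(t^2).
$$
It follows that $s|v|^2\leq1$. Hence $|\nabla\psi(x)|^2=s^2|v|^2\leq s$, which is \eqref{gradient}.

Assume next that $\rho<1$, and let $Y=(\xi,\eta)$ and $Z$ be as in \eqref{tau}. We normalize $Y$ so that
\be\label{normal}
[Z,Y]=2\rho(1-\rho)=[Z,Z]/2.
\ee
Then $\tau=U(Y)/\rho$. The derivatives of $F_\lambda(\tau)+\log\rho$ with respect to $Y$ and $\rho$ vanish. The first condition says that
\be\label{statY}
d\log U(\dot Y)=\frac{[Z,\dot Y]}{[Z,Y]}
\ee
for all $\dot Y$ tangent to $\CC$ at $Y$. The second says that
$$
s\left(-\frac1{1-\rho}+\frac{2\eta}{[Z,Y]}\right)+\frac1\rho=0,
$$
that is, $\eta=\rho-(1-\rho)/s$.

By \eqref{normal}, $Z-Y$ is a null vector whose product with $Z$ is positive, so it lies in $\CC$. Its last coordinate is $2\rho-1-\eta=(1-\rho)(1-s)/s>0$. There is therefore a point $c$ in $\HH^n$ such that, with $C=(c,1)$,
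\be\label{Y}
Y=Z-aC,\qquad a=\frac{(1-\rho)(1-s)}{s}.
\ee
Given \eqref{Y}, the relation \eqref{normal} is equivalent to $[Z,C]=2\rho s/(1-s)$. Since $[Z,C]=1+x\cdot c-2\rho$, this in turn means that
\be\label{rho}
\rho=\frac{1-s}{2}(1+x\cdot c).
\ee

We now keep $s$ and $c$ fixed and let the point vary. For $x'$ near $x$ we define $\rho'$ by \eqref{rho}, put $Z'=(x',2\rho'-1)$, and define $a'$ and $Y'$ by \eqref{Y}. By the equivalence just noted, \eqref{normal} holds for $Z'$ and $Y'$. This implies that $[Y',Y']=0$, so $Y'\in\CC$, and the pair $(U(Y')/\rho',\rho')$ is admissible at $x'$. Hence
$$
\psi(x')=F_\lambda\left(U(Y')/\rho'\right)+\log\rho'
$$
supports $\phi_\lambda$ at $x$.

We first compute its gradient. At $x'=x$ we have $[Y,dY']=0$. Since $Z=Y+aC$, formula \eqref{statY} gives
$$
d\log U(Y')=\frac{[C,dY']}{[C,Y]}=d\log[C,Z']=d\log\rho'
$$
at that point. The first term in $\psi$ is therefore stationary at $x$, and $\nabla\psi=\nabla\log(1+x\cdot c)$ there. Consequently
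$$
1-|\nabla\psi(x)|^2=1-\frac{(x\cdot c)^2-1}{(1+x\cdot c)^2}=\frac2{1+x\cdot c}=\frac{1-s}\rho.
$$

To estimate the Hessian we put $Q=(c,(1+s)/(1-s))$. Then
$$
X'-Y'=a'Q,\qquad[X',Q]=-\frac{2(1-\rho')}{1-s},\qquad[Q,Q]=-\frac{4s}{(1-s)^2}.
$$
Thus $a'=2[X',Q]/[Q,Q]$, so $Y'=\sigma X'$, where $\sigma$ is the reflection \eqref{reflection}. Notice also that $\rho'$ is a constant multiple of $[X',(c,-1)]$, and that $(c,-1)\in\KK$, so Lemma \ref{kernel} applies to $\rho'$. If $m\geq3$,
$$
f=e^{-k\psi}=N(\sigma X')+\lambda(\rho')^{-k}.
$$
By \eqref{reflected} and Lemma \ref{kernel}, $-\Delta_Pf\geq(km/2)f$, and \eqref{log} gives $\Delta_P\psi\geq m/2$. If $m=2$,
$$
\psi=s\log U(\sigma X')+(1-s)\log\rho',
$$
and we get $\Delta_P\psi\geq1$ in the same way.
\end{proof}

\section{Subharmonic functions with small gradient}

When $m=2$, $s$ is the constant $V/(V+\lambda)$, and \eqref{gradient} gives at once that
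\be\label{two}
|\nabla\psi(x)|^2\leq\frac V{V+\lambda}.
\ee
When $m\geq3$, $s$ depends on the point, and we will have to use several values of $\lambda$ together. The reason this helps is that the gradient of $\phi_\lambda$ is controlled by its rate of change in $\lambda$.

Assume then that $m\geq3$, and put $p=1-2/m=k/(k+1)$. Fix $\lambda>0$, a number $0<q<1$ and an integer $J\geq1$. For $j=0,\dots,J$ we let
$$
\theta_j=q^j\lambda^{2/m},\qquad\lambda_j=\theta_j^{m/2}.
$$
Fix also a point $x$. Let $\psi_j$ be a supporting function of $\phi_{\lambda_j}$ at $x$, as in Proposition \ref{support}, and put $g_j=|\nabla\psi_j(x)|$. By \eqref{gradient}, $g_j<1$.

\begin{lma}\label{chain}
With $E=(1+\zeta)^{-k}V$ we have
$$
(1-g_0^2)^{-2/m}\leq(E/\lambda)^{2/m}+q^J+q^{-k}\sum_{j=1}^J(q^{j-1}-q^j)(1-g_j^2)^p.
$$
\end{lma}
\begin{proof}
To an admissible pair at $x$ we associate the numbers $K=(\tau\rho)^{-k}$ and $b=\rho^{-k}\geq1$. Put
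$$
W(\theta)=\min\,(K+\theta^{m/2}b)^{2/m},
$$
with the minimum taken over all admissible pairs. By \eqref{phi}, $W(\theta_j)^{m/2}=\exp(-k\phi_{\lambda_j}(x))$. Let $K_j$ and $b_j$ come from the optimal pair used to define $\psi_j$. For that pair $1-s=\lambda_jb_j/(K_j+\lambda_jb_j)$, so \eqref{gradient} says that
\be\label{harnack}
1-g_j^2\geq\frac{\lambda_jb_j^{1/p}}{K_j+\lambda_jb_j}.
\ee
Since $b_0\geq1$ we get first
\be\label{first}
\theta_0(1-g_0^2)^{-2/m}\leq W(\theta_0).
\ee

Next, for $j\geq1$, the function $(K_j+\theta^{m/2}b_j)^{2/m}$ majorizes $W(\theta)$ and agrees with it at $\theta_j$. For $\theta_j\leq\theta\leq\theta_{j-1}$ its derivative is
$$
\frac{\theta^kb_j}{(K_j+\theta^{m/2}b_j)^p}\leq q^{-k}\frac{\lambda_j^pb_j}{(K_j+\lambda_jb_j)^p}\leq q^{-k}(1-g_j^2)^p,
$$
by \eqref{harnack}. Hence
\be\label{second}
W(\theta_{j-1})-W(\theta_j)\leq q^{-k}(\theta_{j-1}-\theta_j)(1-g_j^2)^p.
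\ee

Finally we bound $W$ from above by choosing $Y=(x,-1)$ in \eqref{tau}. Then $[Z,Y]=2\rho$, and $N(Y)\leq E$ since $[Y,Z_z]=x\cdot z+\zeta\geq1+\zeta$. This gives $K\leq E(1-\rho)^{-k}$, so
$$
W(\theta)^{m/2}\leq E(1-\rho)^{-k}+\theta^{m/2}\rho^{-k}
$$
for all $0<\rho<1$. With $\rho=\theta/(\theta+E^{2/m})$ we find that
\be\label{third}
W(\theta)\leq E^{2/m}+\theta.
\ee
We now add \eqref{first}, the inequalities \eqref{second}, and \eqref{third} for $\theta=\theta_J$. Dividing by $\theta_0=\lambda^{2/m}$ we get the lemma.
\end{proof}

We also need to pass from supporting functions to smooth functions. As in \cite{IRV}, this is done by averaging over isometries.

\begin{lma}\label{smooth}
Let $\phi$ be continuous on $\HH^n$, and let $S$ be a compact subset of an open set $\Omega$. Assume that $\phi$ is supported at every point $x$ by a function $\psi$ which satisfies, at $x$ and for all $P$,
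$$
|\nabla\psi|\leq g,\qquad\Delta_P\psi\geq0,\qquad\Delta_P\psi\geq m/2\ \text{ if }x\in\Omega.
$$
Then there is a smooth $m$-subharmonic function $\Phi$ on $\HH^n$ with $|\nabla\Phi|\leq g$ everywhere and $\Delta_P\Phi\geq m/2$ for all $P$ at points of $S$.
\end{lma}
\begin{proof}
Let
$$
\Phi(x)=\int\phi(\gamma x)\chi(\gamma)\,d\gamma,
$$
where $d\gamma$ is Haar measure on the isometry group, and $\chi\geq0$ is smooth with compact support and integral 1. We take the support so close to the identity that its elements map a fixed neighbourhood $\Omega'$ of $S$ into $\Omega$. Since the group acts transitively, $\Phi$ is smooth. It is a locally uniform limit of finite convex combinations $\Phi_i$ of the functions $\phi\circ\gamma$, and these satisfy the hypothesis of the lemma with $\Omega'$ instead of $\Omega$.

Fix $x$, and let $\Psi=\Phi+d(\cdot,x)^4$. The maximum of $\Phi_i-\Psi$ over the closed unit ball around $x$ is attained at points $x_i$ that tend to $x$. If $\psi_i$ supports $\Phi_i$ at $x_i$, and $i$ is large, then $\psi_i-\Psi$ has a local maximum at $x_i$. At that point $\nabla\Psi=\nabla\psi_i$ and $\Delta_P\Psi\geq\Delta_P\psi_i$. The claims follow when $i\to\infty$, since $\Psi$ and $\Phi$ agree to second order at $x$.
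\end{proof}

We can now prove the result on which the volume estimate rests. It makes no reference to tangent planes or mean curvature.

\begin{thm}\label{potthm}
Let $m\geq2$, and let $\mu$ be a compactly supported measure on $\HH^n$ with density at least one and total mass $V>0$. Let $0<g<1$ satisfy
\be\label{g}
\frac{g^m}{1-g^2}>\frac V{2^m\omega_m},
\ee
and let $\delta>0$. Then there are a compact set $S$ with $\mu(S)>V-\delta$ and a smooth $m$-subharmonic function $\Phi$ on $\HH^n$, such that $|\nabla\Phi|\leq g$ everywhere and $\Delta_P\Phi\geq m/2$ for all $m$-planes $P$ at points of $S$.
\end{thm}
\begin{proof}
The right hand side of \eqref{g} equals $2^{-k}V/\Lambda$. We can therefore fix $\lambda<\Lambda$ so that
\be\label{choice}
\frac{g^m}{1-g^2}>\frac E\lambda,\qquad E=(1+\zeta)^{-k}V,
\ee
for all small $\epsilon$. By Lemma \ref{denslma} and Fatou's lemma, the $\mu$-measure of the open set $\Omega=\{D_\epsilon>\lambda\}$ tends to $V$ as $\epsilon\to0$. We fix $\epsilon$ so small that \eqref{choice} holds and $\Omega$ contains a compact set $S$ with $\mu(S)>V-\delta$. It remains to find a function $\phi$ as in Lemma \ref{smooth}.

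If $m=2$, \eqref{choice} says that $g^2>V/(V+\lambda)$. By Proposition \ref{support} and \eqref{two} we can then take $\phi=\phi_\lambda$.

If $m\geq3$, consider the functions
$$
A(t)=(1-t^2)^{-2/m},\qquad B(t)=-(1-t^2)^p.
$$
Both are convex on $[0,1)$, with positive derivative on $(0,1)$, and
$$
A(g)+B(g)=\left(\frac{g^m}{1-g^2}\right)^{2/m}.
$$
By \eqref{choice} we can choose first $q$ close to 1, and then $J$ large, so that
$$
(E/\lambda)^{2/m}+q^J+(q^{-k}-1)\leq A(g)+B(g).
$$
Put
$$
\alpha=\frac{A'(g)}{A'(g)+B'(g)},\qquad w_j=\frac{q^{j-1}-q^j}{1-q^J},
$$
so that $\sum_1^Jw_j=1$, and define
$$
\phi=\alpha\,\phi_{\lambda_0}+(1-\alpha)\sum_{j=1}^Jw_j\phi_{\lambda_j}.
$$
This function is continuous. At any point $x$ it is supported by the same convex combination $\psi$ of the functions $\psi_j$. Since all $\lambda_j\leq\lambda$, Proposition \ref{support} shows that $\Delta_P\psi\geq0$ at $x$, and that $\Delta_P\psi\geq m/2$ if $x\in\Omega$.

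As for the gradient, Lemma \ref{chain} and the bounds $0\leq(1-g_j^2)^p\leq1$ give
$$
A(g_0)+\sum_{j=1}^J w_jB(g_j)\leq(E/\lambda)^{2/m}+q^J+(q^{-k}-1)\leq A(g)+B(g).
$$
Since $A$ and $B$ lie above their tangents at $g$, it follows that
$$
A'(g)(g_0-g)+B'(g)\sum_{j=1}^J w_j(g_j-g)\leq0.
$$
Therefore
$$
|\nabla\psi(x)|\leq\alpha g_0+(1-\alpha)\sum_{j=1}^J w_jg_j\leq g,
$$
and the proof is complete.
\end{proof}

\section{The isoperimetric inequality}

Let $\VV$ be an $m$-varifold in $\HH^n$ with density at least one, mass $V$ and total first variation $L<\infty$. We apply \eqref{variation} to the gradient of the function in Theorem \ref{potthm}, and get
$$
\frac m2(V-\delta)\leq\int\Delta_P\Phi\,d\VV\leq gL.
$$
Since $\delta$ is arbitrary, $L>0$, and the number $t=mV/(2L)$ is at most $g$ whenever $0<g<1$ satisfies \eqref{g}. The function $g^m/(1-g^2)$ increases continuously from 0 to $\infty$ on $(0,1)$. Hence $t<1$ and
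$$
\frac{t^m}{1-t^2}\leq\frac V{2^m\omega_m}.
$$
Clearing denominators, we have proved our main result.

\begin{thm}\label{isothm}
Let $2\leq m\leq n$, and let $\VV$ be a compactly supported $m$-varifold in $\HH^n$ with density at least one, mass $V$ and total first variation $L<\infty$. Then
$$
L^{m-2}\left(L^2-\frac{m^2}4V^2\right)\geq m^m\omega_mV^{m-1}.
$$
In particular this holds with $V=|M|$ and $L=|\partial M|+\int_M|H|$ if $M$ is a compact immersed $m$-dimensional submanifold of $\HH^n$.
\end{thm}

The last statement follows from \eqref{smoothL}, since the left hand side increases with $L$ once it is positive. Small balls in a totally geodesic $\HH^m$ show that $m^m\omega_m$ cannot be replaced by a larger constant. A disc of radius $r$ in $\HH^2$ has $L=2\pi\sinh r$ and $V=2\pi(\cosh r-1)$, so for $m=2$ equality holds for every $r$.

Dropping the curvature term, we get the Michael--Simon inequality with its best constant.

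\begin{cor}\label{sobolev}
Let $M$ be a compact immersed submanifold of $\HH^n$ of dimension $m\geq2$, and let $f\geq0$ be smooth on $M$. Then
$$
\int_M\left(|\nabla f|+f|H|\right)+\int_{\partial M}f\geq m\,\omega_m^{1/m}\left(\int_Mf^{m/(m-1)}\right)^{(m-1)/m}.
$$
\end{cor}
\begin{proof}
Almost every $t>0$ is a regular value both of $f$ and of its restriction to $\partial M$. Then $M_t=\{f\geq t\}$ is a manifold with corners. Theorem \ref{isothm}, applied to its varifold, gives
$$
|\{f=t\}|+|\partial M\cap M_t|+\int_{M_t}|H|\geq m\,\omega_m^{1/m}|M_t|^{(m-1)/m}.
$$
We integrate this over $t$, using the coarea formula on the left. On the right we use Minkowski's inequality for $f=\int_0^\infty\chi_{M_t}dt$.
\end{proof}

(In codimension at most four, \cite{IRV} has the smaller integrand $(|\nabla f|^2+f^2|H|^2)^{1/2}$. We do not recover this refinement, which makes no difference when $M$ is minimal.)

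For minimal submanifolds of $\HH^n$ we can now use the usual rearrangement argument, \cite{Talenti}, which needs only the coarea formula and the isoperimetric inequality. It shows that functions vanishing on $\partial M$ satisfy the $L^r$-Sobolev inequalities, $1<r<m$, and the Faber--Krahn inequality, with their Euclidean constants.

The inequality in flat space is a limiting case of the theorem.

\begin{cor}\label{euclid}
Let $\VV$ be a compactly supported $m$-varifold in $\R^n$ with density at least one, mass $V$ and total first variation $L$. Then $L^m\geq m^m\omega_mV^{m-1}$. In particular, a compact minimal submanifold of $\R^n$ of any codimension satisfies
$$
|\partial M|^m\geq m^m\omega_m|M|^{m-1}.
$$
\end{cor}
\begin{proof}
The inequality is invariant under scaling of the metric, so by Theorem \ref{isothm} it holds in hyperbolic spaces of any curvature. Let $e^h=(1-r^2|x|^2)^{-1}$. The metric $e^{2h}|dx|^2$ on the ball $|x|<1/r$ is hyperbolic, and $h\to0$ smoothly near the support of $\VV$ when $r\to0$. The varifold $e^{mh}\VV$ has density at least one for this metric, and its mass tends to $V$. Written in Euclidean terms, its first variation along a field $v$ is
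$$
\int e^{mh}\left(\dv_Pv+m\langle\nabla h,v\rangle\right)d\VV
=\int\dv_P(e^{mh}v)\,d\VV+m\int e^{mh}\langle\nabla h-\nabla^Ph,v\rangle\,d\VV.
$$
Its total first variation is therefore at most $L+o(1)$, and we let $r\to0$.
\end{proof}

For $m\geq3$ one expects more than Theorem \ref{isothm}, namely that a minimal submanifold of $\HH^n$ has at least as large boundary as the ball in $\HH^m$ of the same volume. Our proof loses at two places. We discard the term $k|\nabla^P\psi|^2$ in \eqref{log}, and in \eqref{third} we replace the kernel $(x\cdot z+\zeta)^{-k}$ by its maximum. Both losses are absent when $m=2$, and vanish in the Euclidean limit. We do not know how to avoid them in general.

\end{document}
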